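\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{Proof}{\par\medskip\noindent{\em Proof.} }{\hfill$\square$\par\medbreak}
\newcommand{\step}[1]{\par\smallskip\noindent{\em Step #1:}}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\O{\mathcal{O}}\def\GL{\mathrm{GL}_2}
\def\R{\mathcal{R}}\def\T{\mathcal{T}}\def\E{\mathcal{E}}\def\W{\mathcal{W}}
\def\G{\mathcal{G}}\def\HH{\mathcal{H}}\def\X{\mathfrak{X}}\def\U{\mathfrak{U}}
\def\rb{\overline\rho}\def\ot{\widehat\otimes}\def\tr{\mathrm{tr}\,}

\begin{document}
\title{On the modularity of de Rham and trianguline representations over totally real number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
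\maketitle

\begin{abstract}
We prove the Fontaine--Mazur conjecture in regular weight, and its overconvergent analogue, for totally odd two-dimensional $p$-adic representations of any totally real field, provided that the semisimplified reduction is not scalar over $F(\zeta_p)$. This covers every residually irreducible representation, for every prime $p$ and any ramification above $p$. Residual modularity is not assumed.
\end{abstract}

\section{Introduction}
Let $F$ be a totally real field of degree $d$, let $p$ be a prime, and let $\rho:G_F\to\GL(\overline\Q_p)$ be continuous, irreducible, totally odd and unramified almost everywhere. We call $\rho$ {\sl geometric} if it is de Rham with distinct Hodge--Tate weights above $p$, and {\sl modular} if it is a Tate twist of the representation attached to a cuspidal Hilbert eigenform with all weights at least 2. Geometric representations are conjectured to be modular. A companion conjecture, going back to Kisin, predicts that $\rho$ comes from an overconvergent form of finite slope exactly when it is trianguline above $p$.

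Jarvis and Manoharmayum \cite{JM} prove modularity for certain finite flat supersingular $\rho$. They assume that $p$ is odd, that the ramification indices above $p$ are at most $p-1$, and that $\rb$ is modular and irreducible over $F(\zeta_p)$. Their local restrictions have since been removed in parallel weight 2 (\cite{Ki1}, \cite{BLGG}, \cite{KT}). In higher weight, the lifting theorems known to us need $p$ to split completely, or $\rho$ to be potentially diagonalizable \cite{BLGGT}, or conditions on $p$, the weight and $\rb$ (recent examples are \cite{Ji}, \cite{Di2}). For trianguline representations there are results of Emerton \cite{Em} over $\Q$ and of Bellovin \cite{Bel}; the general local obstacle is described by Breuil, Hellmann and Schraen \cite{BHS}.

Residual modularity is known over $\Q$ \cite{KW} and over a few real quadratic fields (see \cite{DP}). Elsewhere one has had to settle for potential modularity. Thorne \cite{Th} has recently proved potential modularity with no residual hypothesis for ordinary, potentially crystalline representations of weight 2; see also \cite{DT}.

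\subsection*{Outline of the method}
We first show that any two non-ordinary components of the trianguline variety merge after a finite extension of the local field. The main tool is a twisted form of Colmez's theorem \cite{Co} that algebraic numbers are dense in $B_{dR}^+$.

Next we join two congruent global representations by an approximate family over a soluble extension, and make the family exact by allowing ramification at Taylor--Wiles primes. This gives a lifting theorem. The idea of correcting a close approximation, with losses depending only on the image, is taken from \cite{Th}, \cite{NT} and \cite{FKP}.

Finally we descend from potential modularity. Potentially modular representations which are not modular would satisfy a trace formula of their own, by an argument in the style of Borel and Dwork. A parity argument modelled on genus theory shows that such a formula is impossible.

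\subsection*{Notation}
The cyclotomic character $\epsilon$ has Hodge--Tate weight 1. Frobenius elements are geometric and correspond to uniformisers, and for an eigenform $\mathrm{Frob}_v$ has characteristic polynomial $X^2-T_vX+q_vS_v$. The coefficient field $E\supset\O\ni\varpi$ is finite over $\Q_p$, and is enlarged freely. We write $\rb$ for the semisimplified reduction.

We call $\rho$ {\sl large} if the Zariski closure of its image contains $\mathrm{SL}_2$. Equivalently, some commutator $[\rho(g)^{60},\rho(h)^{60}]$ has trace different from 2. A geometric representation which is not large is induced from a Hecke character of a CM field, and so is modular.

A {\sl base change} is a tower of totally real cyclic extensions. It can be chosen with prescribed completions at finitely many finite places, and disjoint from a given field (\cite{Ta2}, Lemma 2.2). Modularity of large representations ascends and descends along it.

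\subsection*{Summary of results}
Our only residual hypothesis is
$$\rb(G_{F(\zeta_p)})\ \mbox{does not consist of scalars.}\leqno{\rm(H)}$$
It holds whenever $\rb$ is irreducible, because $F(\zeta_p)/F$ is cyclic.

\begin{theorem}\label{main}
Let $F$, $p$ and $\rho$ be as in the first paragraph, and assume {\rm(H)}.
\begin{enumerate}
\item If $\rho$ is geometric, then it is modular.
\item If $\rho$ is large and $\det\rho$ is de Rham, then $\rho$ is overconvergent {\rm(Definition \ref{oc})} if and only if it is trianguline at every place above $p$.
\end{enumerate}
\end{theorem}

The first part is Theorem 1.1 of \cite{JM} without its hypotheses on the prime, the ramification, the weight, the local shape of $\rb$, irreducibility over $F(\zeta_p)$, or the existence of a modular lift. The descent step does not need (H).

\begin{theorem}\label{descent}
If $\rho$ becomes modular over a finite totally real Galois extension of $F$, then $\rho$ is modular.
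\end{theorem}

We fall short of the full conjectures when $\rb$ is a twist of $1\oplus\overline\epsilon^{\,i}$. In that case there are no Taylor--Wiles primes with distinct residual eigenvalues, and our patching argument does not apply.

\section{Local deformations and cohomology groups}
Let $K/\Q_p$ be finite, let $\T_K$ be the space of characters of $K^\times$, and let $\R(\delta)$ be the $(\varphi,\Gamma)$-module over the Robba ring attached to $\delta\in\T_K$. Fix a residual representation of $G_K$, and consider its framed lifts $r$ with determinant $\psi$.

A pair $(r,\delta)$ is {\sl saturated} if $D^\dagger_{rig}(r)$ is an extension of $\R(\psi\delta^{-1})$ by $\R(\delta)$. It is {\sl regular} if in addition $H^0$ and $H^2$ vanish for both modules $\R((\delta^2\psi^{-1})^{\pm1})$; this excludes a discrete set of $\delta$. Its {\sl slope} is the valuation of $\delta$ on a uniformiser. The trianguline variety $X_K$ is the Zariski closure of the regular pairs.

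Suppose that $r$ is semistable, with weights $h_\tau>h_\tau-k_\tau$ and eigenvalues $\alpha,\beta$ of the linearised Frobenius. A {\sl refinement} is a $(\varphi,N)$-stable line. If its eigenvalue is $\alpha$, its parameter is $\delta=\mathrm{unr}(\alpha)\prod\tau^{h_\tau}$. The pair $(r,\delta)$ is saturated if the refinement is {\sl non-critical}, that is, transverse to every Hodge line. A crystalline $r$ always has a refinement of positive slope.

\begin{lemma}\label{X}
\begin{enumerate}
\item $X_K$ is equidimensional of dimension $3+2[K:\Q_p]$. At a regular pair it is smooth over $\T_K$, and its tangent vectors are trianguline deformations.
\item At every point of $X_K$ there is a non-zero map $\R(\delta)\to D^\dagger_{rig}(r)$. The existence of such a map is a Zariski closed condition in any family.
\item Every saturated pair lies in $X_K$.
\item A refined semistable pair is a limit of non-critical semistable pairs of the same weights for which $\alpha/\beta$ is not a root of unity. In particular it lies in $X_K$.
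\end{enumerate}
\end{lemma}
\begin{Proof}
The first part is \cite{BHS}, Th\'eor\`eme 2.6 and its proof, the determinant being fixed by twisting. The second follows from the finiteness and base change theorems of \cite{KPX}.

For the third, represent the cohomology of $\R(\delta'^2\psi^{-1})$ near $\delta$ by a minimal complex. Its term in degree 2 has rank at most 1. So the space of pairs ($\delta'$, cocycle) is cut out by at most one equation in a vector bundle over a neighbourhood of $\delta$. As $\dim\T_K\ge2$, none of its components lies over the single point $\delta$. Near the given pair, the resulting family of extensions comes from a family of Galois representations (\cite{KL}, Theorem 0.2).

For the last part, move the Hodge lines, and also $\alpha$ and $\beta$ if $N=0$. Such perturbations come from nearby lifts, because the semistable deformation space is formally smooth over the stack of filtered $(\varphi,N)$-modules (\cite{Ki2}, 3.3.1).
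\end{Proof}

Now assume $E\subset K$. Let $C$ be the completion of $\overline K$, and put $B_r=B_{dR}^+/t^r$; by \cite{Co}, $\overline K$ is dense in $B_r$. Let $A$ be a reduced affinoid $E$-algebra, and let $\mu$ be an $A$-linear combination of continuous homomorphisms $G_K\to E$. Put $\eta=\exp\mu$, defined on an open subgroup. Since $H^1(G_K,B_r)=K\log\epsilon$, the class of $\mu$ is $w\log\epsilon$ for some $w\in K\otimes_EA$.

\begin{proposition}\label{dense}
Suppose that $w-1,w,\dots,w+r-1$ are units. Then the elements $x\in M=B_r\ot_EA$ such that $\eta(g)g(x)-x\in A$ for all $g$ in some open subgroup of $G_K$ are dense in $M$.
\end{proposition}
\begin{Proof}
\step{I} Write $\mu(g)=w\log\epsilon(g)+(g-1)y_0$. After subtracting an element of $\overline K\otimes A$ from $y_0$ and enlarging $K$, the series $e=\exp y_0$ converges. Put $dx(g)=\epsilon(g)^wg(x)-x$. Multiplying by $e$, we must prove the density of the $A$-module $Y$ of those $x$ for which $dx$ takes values in $Ae$ on an open subgroup.

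By Tate's computation \cite{Tate}, $H^0$ and $H^1$ of $M(\epsilon^w)$ vanish on every open subgroup $G_L$. So each $b\in Z^1(G_L,A(\eta))$ determines a unique $x$ with $dx=be$. In particular $Y$ surjects onto its analogue for $r-1$. By induction it is enough to show that the closure of $Y$ contains $t^{r-1}M$.

\step{II} Let $n$ be large, $K_n=K(\zeta_{p^n})$ and $t_n=t/p^n$. Let $L/K_n$ be a finite extension whose different divides $p^3$. We write $O(a)$ for $a$ times an element bounded independently of $n$, $L$ and $g$, and $O_n(a)$ for $\sum_jt_n^jO(a)$. We claim that
\begin{equation}\label{est}
dx=O_n(p^{nr}a)\ \mbox{on }G_L\quad\Longrightarrow\quad x=O(a).
\end{equation}
It suffices to show, in each graded piece $t^jM/t^{j+1}M$, that $dx=O(p^na)$ implies $x=O(a)$. For then one subtracts from $x$ successive terms $t^jO(p^{n(r-1-j)}a)$.

If $L=K_n$, the Ax--Sen--Tate theorem reduces us to $x\in\widehat K_\infty\ot A$. On the kernel of Tate's normalised trace, $\gamma_n-1$ has uniformly bounded inverse, where $\gamma_n$ generates $\mathrm{Gal}(K_\infty/K_n)$; the twist is a small perturbation of this. On $K_n\otimes A$ the twisted operator is $p^n(w+j)$ times a bounded unit.

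For general $L$, take an $\O_{K_n}$-basis $a_i$ of $\O_L$, with dual basis $a_i^*\in p^{-3}\O_L$. Let $x_i$ be the sum of the twisted conjugates of $a_ix$ under coset representatives of $G_{K_n}/G_L$, one of which is 1. The case just treated bounds the $x_i$, and $x=\sum a_i^*x_i$. This proves (\ref{est}).

\step{III} We construct $s\in p^2\O_{\overline K}$, lying in an extension of $K_n$ with different dividing $p^2$, such that $\sigma=s+t_n$ is $O(1)$ in $B_{r+1}$. As in \cite{Co}, take a root $u$ of $u^N+p^2u=\zeta_{p^n}$, with $N$ a high power of $p$. The different of $K_n(u)/K_n$ divides $p^2$. Write $u=[u^\flat](1+\nu)$ with $\nu\in tB_{r+1}$. The equation expresses $p^2\nu$ as a bounded element plus $\nu^2$ times a bounded polynomial in $\nu$. As $\nu$ is nilpotent, it is bounded independently of $N$, for fixed $n$. Put $s=\log(\zeta_{p^n}u^{-N})$. Since $\zeta_{p^n}=[\zeta_{p^n}^\flat]\exp(-t_n)$,
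$$s+t_n=\log[\zeta_{p^n}^\flat(u^\flat)^{-N}]-N\log(1+\nu).$$
The first term is $O(1)$, and the second tends to 0 as $N$ grows.

Fix $z\in\O_{\overline K}$; we may assume $z\in K$. Let $L\ni s$. The element $\log[\exp(zs^r)^\flat]$ is $O(1)$, so equals $z\sigma^r+ty$ with $y=O(1)$ in $B_r$. Applying $g-1$ to it gives $\kappa(g)t$, for a Kummer cocycle $\kappa\in Z^1(G_L,\Z_p(1))$. With $\lambda(g)=(\epsilon(g)-1)/p^n$ we have $g\sigma=\sigma+\lambda t$, whence
$$\kappa=zr\lambda\sigma^{r-1}+(g-1)y+O_n(p^n).$$
It follows that
$$x'=zr\sum_{j=0}^{r-1}\binom{r-1}{j}\frac{s^{r-1-j}t_n^j}{w+j}+p^ny
\qquad\mbox{satisfies}\qquad dx'=p^n\kappa+O_n(p^{2n}).$$
As $p^ns\to-t$, we also have
\begin{equation}\label{lim}
p^{n(r-1)}x'\longrightarrow\frac{z\,r!\,(-t)^{r-1}}{w(w+1)\cdots(w+r-1)}\qquad(n\to\infty).
\end{equation}

\step{IV} Fix $m$. Choose a finite $K'/K$ over which $\eta\equiv1\bmod p^m$, and $e'\in K'\otimes A$ with $e-e'=O(p^m)$. The valuation of the different of $K'K_n/K_n$ tends to 0 \cite{Tate}. So for large $n$ we may take for $L$ any unramified extension of $K'K_n(s)$.

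The obstruction to lifting $\kappa\bmod p^m$ to $b\in Z^1(G_L,A^\circ(\eta))$ lies in $H^2(G_L,A^\circ(\eta))$. By duality this is the module of coinvariants of $A^\circ(\eta\epsilon^{-1})$. Since $w-1$ is a unit, the coinvariants of inertia are killed by a power of $p$. So, high in the unramified tower, corestriction is an isomorphism and restriction is multiplication by the degree. We may therefore choose $L$ so that $b$ exists.

Take $x\in Y$ with $dx=p^{nr}be$. By (\ref{est}), $x-p^{n(r-1)}e'x'=O(p^m)$. So the closure of $Y$ contains $e$ times the limit in (\ref{lim}). As $z$ varies, these elements generate a dense submodule of $t^{r-1}M$.
\end{Proof}

\begin{theorem}\label{local}
Let $C_0,C_1$ be irreducible components of trianguline varieties for $K$ with determinant $\psi$. Suppose that both contain a point of slope zero, or that both contain a point of positive slope. Then, for every sufficiently large $L/K$, restriction maps $C_0$ and $C_1$ into one irreducible component of $X_L$.
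\end{theorem}
\begin{Proof}
Call a saturated pair {\sl general} if no Sen weight of $\delta^2\psi^{-1}$ is an integer. General pairs are dense, and stay regular on restriction. A regular pair lies on only one component. So it is enough to join two general pairs, over some $L$, by a chain of families of saturated pairs over irreducible affinoids, with consecutive families meeting in regular pairs. On an open subgroup, such a family is residually trivial and can be twisted to have determinant $\psi$. Any two bases can be joined inside $\GL$. We may thus ignore bases and twists.

In slope zero the representations are reducible. Scale the extension classes to zero, and join the characters by $\chi_0^{1-T}\chi_1^T$.

In positive slope we use the equivalence between $(\varphi,\Gamma)$-modules and equivariant bundles on the Fargues--Fontaine curve for $E$ (\cite{Be}, \cite{FF}). Let $q=\#\O/\varpi$, and choose a rational $a$ with $a<1<qa$. Let $B$ be the ring of functions on the annulus $a\le\log|[\varpi^\flat]|/\log|\varpi|\le qa$, and $B'$ that on its boundary at $a$. Both restriction and $\varphi$ map $B$ to $B'$. We recall the following from \cite{FF}.
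\begin{itemize}
\item $\varphi-1:B\to B'$ is surjective with kernel $E$.
\item $B$ is a principal ideal domain whose residue fields are untilts of $C^\flat$.
\item The Lubin--Tate period $t_E$ satisfies $\varphi t_E=\varpi t_E$ and $gt_E=\chi_{LT}(g)t_E$. It generates the same ideal of $B$ as $\varpi-[\varpi^\flat]$, and $B/t_E^r=B_r$.
\end{itemize}

For $\alpha\in A^\times$ topologically nilpotent and $c\in B'\ot A$, the matrix
$P=\left(\begin{smallmatrix}\alpha^{-1}&\alpha c\\0&\alpha\end{smallmatrix}\right)$ describes an extension of line bundles. Put $\partial=\varphi-\alpha^{-2}$. Call $(\alpha,c)$ {\sl trivial} if $P=\varphi(U)U^{-1}$ with $U\in\GL(B\ot A)$. This is an open condition on $c$: for small $Z$ one solves $(\varphi-1)Z'=Z(1+Z')$ by iteration, using a bounded right inverse of $\varphi-1$.

Call $(\alpha,c)$ {\sl $\chi$-equivariant} if $\chi(g)gc-c=\partial a_g$ for a continuous cocycle $a$ on some $G_L$ with values in $(B\ot A)(\chi)$. If both conditions hold, then
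$g\mapsto U^{-1}\left(\begin{smallmatrix}\chi(g)&-a_g\\0&1\end{smallmatrix}\right)g(U)$
is a representation into $\GL(A)$. It is a family of saturated pairs, for which $\delta^2\psi^{-1}$ is an unramified twist of $\chi$. Up to twist, our two general pairs arise in this way from data $(\varpi^{s_i},c_i,\chi_i)$ over $E$, with $s_i>0$.

\step{I} We join the $(\varpi^{s_i},c_i)$ by trivial families, ignoring the Galois action. A unimodular row $f\in(B\ot A)^2$ with $\varphi f=\alpha f$ is the bottom row of some $U\in\mathrm{SL}_2$. It therefore gives a trivial $(\alpha,c)$, with $c$ determined modulo $\partial(B\ot A)$, and every trivial datum arises in this way.

Put $x_1=\varpi^\flat$, $x_2=x_1^{p+1}$ and $f'_i=\sum_{n\in\Z}\alpha^{-n}[x_i^{q^n}]$. At a Berkovich point where $f_i'$ vanishes, two consecutive terms have equal size, so $|[x_i]|^{q^n(q-1)}=|\alpha|$ for some $n$. This cannot hold for both $i$. So $f'$ is unimodular over an annulus in $\alpha$ containing $\varpi^{s_0}$ and $\varpi^{s_1}$.

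It remains to join a given $f$ to $f'$ for fixed $\alpha\in E$. Changing $f$ by $\mathrm{SL}_2(E)$, we may assume $\det(f,f')\ne0$. The row $(1-T)f+Tf'$ can vanish only over the finitely many zeros $x$ of this determinant, and there for at most one value $T_x\ne0,1$ in the residue field of $x$. That field has the same value group and residue field as $\overline E$. So there is $b\in\overline E$ with $|T_x-b|<\min(|b|,|b-1|)$. For each $x$ with $|T_x|\le1$, remove this open disc about $b$, and its conjugates, from the closed unit disc. What remains is a connected affinoid containing 0 and 1, over which the row is unimodular.

\step{II} We approximate these three families by $\epsilon^R$-equivariant ones, for a large integer $R$. The function $\varpi/(\varpi-[\varpi^\flat])$ reduces to 0 on one boundary of the annulus and to 1 on the other. Iterating $X\mapsto3X^2-2X^3$ on it shows that $B[1/t_E]$ is dense in the product of the two boundary rings. So $c$ is approximated by $\partial h$, with $h\in t_E^{-R}B\ot A$ for all large $R$. By Colmez's theorem we may take the polar part of $h$ in $t^{-R}\overline K\otimes A$. Then $a_g=\epsilon(g)^Rgh-h$ has no pole, as required.

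Where two families met, we now have two nearby equivariant values of $c$, and we join them linearly. These pairs are regular once $R>2s_i+1$: an irregular character $\delta^2\psi^{-1}$ with all weights $R$ would force $2s_i\ge R-1$.

\step{III} We pass from $\chi_i$ to $\epsilon^R$. Put $r=2s_i$, $\chi=\chi_i^{1-T}\epsilon^{RT}$ and $\eta=\chi\chi_{LT}^{-r}$. Then $w=(1-T)k+TR-r$ with $k\notin\Z$. Proposition \ref{dense} applies over the unit disc with finitely many small discs removed, none containing 0 or 1.

As $\varphi-1$ is surjective, $c_i=\partial(x/t_E^r)$ for some $x\in B$. Approximate $x$ by an element $x'\in B\ot A$ with $\eta(g)gx'-x'=b(g)+t_E^ra_g$, where $b(g)\in A$. Since $\partial(t_E^{-r})=0$, the family $\partial(x'/t_E^r)$ is $\chi$-equivariant. It is as close to $c_i$ as we wish. Join its fibre at $T=0$ linearly to $c_i$, and its fibre at $T=1$ linearly to the end of the chain of Step II.
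\end{Proof}

\section{The deformation problem}
Fix $\rb$ satisfying (H), and a totally odd de Rham character $\psi$ lifting $\det\rb$. Condition (H) says that $\rb(G_{F(\zeta_p)})$ contains a non-scalar element of order prime to $p$. All base changes will be chosen to preserve this.

For a finite set $S$ of finite places, containing those above $p$, let $R_S$ be the universal ring for pseudo-deformations of $\rb$ unramified outside $S$ with determinant $\psi$. Let $\X$ be its rigid generic fibre. A {\sl Taylor--Wiles set of level $n$} is a finite set of places $v\notin S$ such that $q_v\equiv1\bmod p^n$ and $\rb(\mathrm{Frob}_v)$ has distinct eigenvalues.

\begin{lemma}\label{embed}
Let $\G\to\HH$ be a surjection of finite groups whose kernel is a $p$-group. Let $G_F\to\HH$ be a surjection under which each complex conjugation has a lift to $\G$ of order at most $2$. After a base change, it lifts to a surjection $G_F\to\G$.
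\end{lemma}
\begin{Proof}
We show that complex conjugations can moreover be sent to conjugates of the given lifts. By induction we may then take the kernel $M$ to be elementary abelian. All extensions will be disjoint from the field $L$ cut out by $\HH$ and $\mu_p$.

The obstruction in $H^2(F,M)$ is trivial at the real places, and a base change makes it locally trivial everywhere. A further cyclic extension of degree $p$ kills it. Indeed, restriction on locally trivial classes is dual to corestriction on locally trivial classes in $H^1(M^*)$. The latter are inflated from the Galois group of $L$, so they are restrictions, and corestriction multiplies them by $p$.

Thus a lift exists. We may twist it by a cocycle with prescribed classes at the real places and at finitely many places split in $L$, since the decomposition groups there are cyclic (\cite{NSW}, 9.2.3). This corrects the complex conjugations and makes the image contain $M$.
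\end{Proof}

\begin{theorem}\label{family}
Let $\rho_0,\rho_1\in\X(E)$ be large, with lattices having the same reduction. Let $\mathcal C$ be a connected normal affinoid with $E$-points $c_0,c_1$. For $v\in S$, let $r_v$ be a residually trivial family of representations of $G_{F_v}$ over $\mathcal C$, with determinant $\psi$, which specialises to $\rho_i$ at $c_i$. After a base change there exist:
\begin{itemize}
\item a smooth connected affinoid $\mathcal B$ with $E$-points $b_0,b_1$, and a complete Noetherian local subring $\Lambda\subset\O(\mathcal B\times\mathcal C)^\circ$;
\item Taylor--Wiles sets $Q_n$ of level $n$, of size $h$ independent of $n$, avoiding any given finite set;
\item representations $G_{F,S\cup Q_n}\to\GL(\Lambda/p^n)$ with determinant $\psi$, which specialise to $\rho_i$ at $(b_i,c_i)$ and are conjugate to $r_v$ at each $v\in S$.
\end{itemize}
\end{theorem}
\begin{Proof}
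\step{I} Let $\Lambda_0$ be the completed tensor product of $\O[[T]]$ and the rings of odd framed lifts at the real places. Its generic fibre is smooth and connected \cite{KW}. Together with $T=0$ and $T=\varpi$, the $\rho_i$ define points $b_0,b_1$, and $\Lambda_0$ surjects onto $\O\times_{\O/\varpi}\O$.

Let $\HH$ be the image of $(\rho_0,\rho_1,\epsilon)$. Let $\G\subset\GL(\Lambda_0)\times\Z_p^\times$ consist of the elements lying over $\HH$ whose determinant is in $\O^\times$. Then $\G\to\HH$ is surjective with pro-$p$ kernel, and complex conjugations lift to involutions.

By (H), $\G$ contains an element $(g_1,1)$ of order prime to $p$ with $g_1$ residually non-scalar. By largeness it has conjugates $g_2,g_3$ such that the determinant $\Delta\in\Lambda_0$ of the three elements $\xi_i=2g_i-\tr g_i$ of $\mathfrak{sl}_2$ vanishes at neither $b_0$ nor $b_1$.

The Lie algebra of $\HH$ is reductive, so $\epsilon$ is non-trivial on its centre. The centre acts by the same scalars on $\rho_0$ and $\rho_1$. Hence $\G$ has a central element $\tau$ with $\epsilon(\tau)\ne1$.

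\step{II} Choose a connected affinoid open $\mathcal B\ni b_0,b_1$ on which $\Delta$ is invertible. Let $\Lambda$ be topologically generated by the images of $\Lambda_0$ and of the local lifting rings, together with the following finitely many topologically nilpotent elements. First, take $p^c/((\epsilon(\tau)-1)\Delta)$ for a large $c$. Second, take generators of $\mathfrak m^k/p$ for a large $k$, where $\mathfrak m$ is the maximal ideal of any of these rings. Then all these rings have finite image in each $\Lambda/p^N$. Let $J$ be the kernel of $\Lambda\to\O\times\O$, so that $J\cap p^N\Lambda=p^NJ$. Put $j=c+2$ and $N=2j$.

Apply Lemma \ref{embed} to deep finite quotients of $\G$ and $\HH$. Then make a disjoint base change, after which the resulting homomorphism is unramified, and both it and the $r_v\bmod p^N$ are trivial at $S$. Gluing it to $(\rho_0,\rho_1)$ gives
$$r^{(N)}:G_{F,S}\longrightarrow\GL(\Lambda/p^NJ),$$
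which is conjugate to $r_v$ at each place of $S$.

\step{III} Put $M=\mathfrak{sl}_2\otimes J/p^jJ$, with Tate dual $M^*$. Let $H$ be the kernel of $(r^{(N)}\bmod p^N,\epsilon)$. Choose $\sigma_i\in\ker\epsilon$ mapping to $g_i$, by taking prime-to-$p$ parts of preimages. Since $r^{(N)}$ has finite image modulo $p^N$, all cocycles $G_{F,S}\to M^*$ factor through one finite quotient, which we take to dominate that image. Choose $Q_n$ of level $n+j$ whose Frobenius elements run through the images of the three cosets $H\sigma_i$ in this quotient.

Let $z\in H^1(G_{F,S},M^*)$ be trivial at $Q_n$. For $g\in H$ we get $z(g)\in(\sigma_i-1)M^*$, so $z(g)$ annihilates each $\xi_i\otimes J$. Hence $\Delta z$ is inflated from $G_F/H$. A preimage of $\tau$ is central in that group, so $p^cz=0$. Thus $p^c$ kills the group $\mathrm{Sel}$ of such classes.

\step{IV} For $N\le a<n$, suppose we have $r^{(a)}$ modulo $p^aJ$, unramified outside $S\cup Q_n$, conjugate to $r_v$ at $S$, and congruent to $r^{(N)}$ modulo $p^jJ$. Its reduction modulo $p^{a-1}J$ lifts locally to $\Lambda/p^{a-1+j}J$. At $S$ we use $r_v$. At real places we rescale a lift of trace zero. At $Q_n$ it is a sum of two characters which are trivial on inertia modulo $p^jJ$, and these lift because $q_v\equiv1\bmod p^{n+j}$.

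By Poitou--Tate duality, the obstruction to a global lift with the prescribed restrictions at $S$ lies in a quotient of the dual of $\mathrm{Sel}$. Lowering both exponents by $c$ multiplies the obstruction by $p^c$, and so kills it. Hence $r^{(a)}\bmod p^{a-1-c}J$ lifts to a representation $r^{(a+1)}$ modulo $p^{a+1}J$, and the induction continues.
\end{Proof}

\section{Hecke algebras and $p$-adic modular forms}
Put $\T=\prod_{v|p}\T_{F_v}$, and let $\W$ be the $d$-dimensional space of characters of $(\O_F\otimes\Z_p)^\times$. We use the description of the eigenvariety as a Zariski closure.

\begin{definition}\label{oc}\rm
A point $\rho\in\X$ is {\sl overconvergent} if, for some $\delta$, the pair $(\rho,\delta)$ lies in the Zariski closure in $\X\times\T$ of the pairs $(\rho',\delta')$ with $\rho'$ modular and $(\rho'|_{G_{F_v}},\delta'_v)$ saturated for all $v|p$.
\end{definition}

Suppose that $d$ is even and that $\psi$ is crystalline above $p$. Take a totally definite quaternion algebra split above $p$, and a tame level. Buzzard \cite{Bu} defines Banach modules of overconvergent forms with central character $\psi\epsilon$. They carry operators $U_v$ of norm at most 1 whose product is compact. Their $\rb$-parts give a closed eigenvariety $\E\subset\X\times\T$, normalised so that a refined classical form gives the parameter of its refinement. We use two standard properties.
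\begin{itemize}
\item[(E1)] $\E$ is equidimensional of dimension $d$, and finite over a Fredholm hypersurface in $\W\times\mathbb G_m$. The locus of slope zero at $v$ is open and closed.
\item[(E2)] An eigenform of algebraic weight with all $k_\tau>0$ is classical, unless some theta operator takes it to a non-zero eigenform for $(\rho,\delta\tau^{-k_\tau})$.
\end{itemize}
Call a classical point {\sl generic} if at each $v|p$ it is crystalline and non-critical, with $|\beta|<|q_v\alpha|$. Such a point gives regular pairs, and stays generic under base change. Since slopes are non-negative, a point of algebraic weight is classical and generic once all $k_\tau$ are large compared with its slopes.

\begin{lemma}\label{fred}
Let $F'/F$ be totally real, with $F$ of any degree. Let $Y\subset\X\times\T$ be closed and irreducible, of dimension at least $d$, and suppose that restriction maps $Y$ into an eigenvariety for $F'$. Then the points which become classical and generic over $F'$ are Zariski dense in $Y$, and the set of places of slope zero is constant on $Y$.
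\end{lemma}
\begin{Proof}
Restriction is finite on $\X$, $\T$ and $\W$. By (E1), $Y$ is therefore finite over an irreducible Fredholm hypersurface over a component of $\W$. Its image in that component is Zariski open, so $Y$ has a point of algebraic weight. A neighbourhood of this point has bounded slopes, and is finite over a ball in $\W$, onto which each of its components surjects. Algebraic weights with all $k_\tau$ large are Zariski dense in the ball. The last assertion follows from (E1).
\end{Proof}

\begin{lemma}\label{partner}
Let $P$ be a set of places above $p$, and $\Sigma$ a finite set of places prime to $p$. Suppose that $\rb$ comes from an eigenform which is potentially ordinary at $P$. After a base change, there is a generic classical point $(\rho_0,\delta_0)$ with $\rho_0$ large of determinant $\psi$, which has slope zero exactly above $P$, is special above $\Sigma$, and is unramified at all other places prime to $p$.
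\end{lemma}
\begin{Proof}
By Hida theory we may start in parallel weight 2. We work throughout in the $P$-ordinary part, with a level above $p$ deep enough to be neat. By (H), $\rb$ is not Eisenstein in the sense of \cite{JM}, so Ihara's lemma applies (\cite{KW}, II, \S7). Make a base change so that $\rb$ is trivial, $q_v\equiv1\bmod p$, and the form has Iwahori level, at $\Sigma$ and at one further place. Raise the level at these places one at a time, as in \cite{Ki1}, \S3.5. After each step, take a quadratic extension split at the places already treated and inert at the others, and pass to the quaternion algebra ramified at the treated places. We obtain a form $\pi$ without CM which is special above $\Sigma$. After a base change it has Iwahori level, and we view it on the algebra ramified at $\Sigma$.

Let $\Sigma'$ be the set of its other special places prime to $p$. We remove these by the base change argument of Skinner and Wiles \cite{SW}, carried out modulo $p^m$. Choose $g,g'$ and $m$ such that $\mathfrak t=\tr[g^2,g'^2]-2$ is non-zero modulo $p^{m-1}$ on $\pi$. A disjoint base change gives $q_v\equiv1\bmod p^m$ on $\Sigma'$. Map the product of the Iwahori subgroups at $\Sigma'$ to $\Z/p^m$ through the ratios of the diagonal entries, surjectively on each factor. The forms whose level is the kernel are free over $\O[\Z/p^m]$. So their torsion-free quotient belonging to characters of order greater than $p$ surjects onto the forms of Iwahori level modulo $p^{m-1}$, and is not killed by $\mathfrak t$. It therefore contains a non-CM eigenform which is principal series at $\Sigma'$. After a base change, this form is unramified there and has finite slope above $p$.

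After a base change of $p$-power degree, we can twist by a residually trivial character to make the determinant $\psi$. This gives a point of $\E$ for the algebra ramified at $\Sigma$, with maximal tame level. By Lemma \ref{fred}, move along its component to a large generic classical point. Choose a refinement of positive slope at each $v\notin P$, and move once more.
\end{Proof}

\section{Patching along a family}

\begin{theorem}\label{patch}
Let $\rho\in\X$ be large, with $(\rho|_{G_{F_v}},\delta_v)\in X_{F_v}$ for all $v|p$. Suppose that $\rb$ comes from an eigenform which is potentially ordinary wherever $\delta_v$ has slope zero. Then, after a base change, $(\rho,\delta)$ lies on an eigenvariety $\E$. If $\rho$ is geometric and semistable above $p$, and $\delta$ is the parameter of a refinement, then $\rho$ is modular.
\end{theorem}
\begin{Proof}
\step{I} After a base change, $d$ is even, $\psi$ is crystalline above $p$, $\rho$ is special at a set $\Sigma$ and otherwise unramified away from $p$, and we have $(\rho_0,\delta_0)$ as in Lemma \ref{partner}. Put $\rho_1=\rho$, and choose lattices with semisimple reduction, which we may assume trivial at $\Sigma$ and above $p$. At $v\in\Sigma$ the two representations become isomorphic after an unramified extension, and we join them by conjugation.

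For $v|p$, choose a component of $X_{F_v}$ through $(\rho,\delta_v)$. In the semistable case, choose it to contain a sequence as in Lemma \ref{X}(4). By Theorem \ref{local}, after a base change one component contains both this and $(\rho_0,\delta_{0,v})$. Its normalisation is connected and quasi-Stein. So some connected affinoid in the normalisation contains lifts of both points, and of a subsequence converging to the lift of $(\rho,\delta_v)$.

Apply Theorem \ref{family} to the product $\mathcal C$ of these families. Use the algebra split at all finite places, with a tame level made neat at an auxiliary place, which we add to $S$.

\step{II} Patch along the sets $Q_n$ by means of an ultrafilter, choosing a residual Frobenius eigenvalue at each place. The rings $R_{S\cup Q_n}$ have a bounded number of generators (\cite{NT}, \S2). As the residual eigenvalues are distinct, the usual construction (as in \cite{CEG}, \S2) gives a complete Noetherian local algebra $R_\infty$ over $S_\infty=\O[[\Z_p^h]]$, and a patched completed homology module $M_\infty$. The latter is finite free over the Iwasawa algebra, with coefficients in $S_\infty$ and fixed central character, of $\GL(\O_F\otimes\Z_p)$. Modulo the augmentation ideal of $S_\infty$ we recover $R_S$ and the original completed homology.

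Buzzard's construction uses only this freeness and the action of $\GL(F\otimes\Q_p)$. It gives a closed subspace $\E_\infty\subset\X_\infty\times\T$, equidimensional of dimension $h+d$, whose fibre over the origin is $\E$. Property (E2) holds for it.

The representations of Theorem \ref{family} give in the limit a map $R_\infty\to\Lambda$. Together with the local parameters, this defines $\mathcal B\times\mathcal C\to\X_\infty\times\T$.

\step{III} Near an absolutely irreducible point of $\X_\infty$, the limiting pseudo-representation comes from a representation. Let $Z_\infty\subset\X_\infty\times\T$ be the locus there where all the local pairs lie in the $X_{F_v}$. We claim that $\E_\infty\subset Z_\infty$ near every absolutely irreducible point of algebraic weight.

Fix regular Hodge--Tate weights. Consider semistable representations of $G_{F_v}$ with these weights and given residual pseudo-representation, together with a Frobenius eigenvalue. By \cite{WE}, they form a closed subscheme of an affine scheme of finite type over the local pseudo-deformation ring with $p$ inverted. Fix $\gamma_1,\gamma_2\in G_F$ generating the matrix algebra at our point. By invariant theory, wherever they still generate it, membership of this subscheme is equivalent to polynomial identities between the eigenvalue and traces of words in $\gamma_1$, $\gamma_2$ and $G_{F_v}$.

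By local-global compatibility, the squares of these identities, with $U_v$ as the eigenvalue, kill the classical forms of that weight at every level $Q_n$. Hence they kill the patched classical forms. So the points of $\E_\infty$ with algebraic weight and large $k_\tau$ lie in $Z_\infty$. They are Zariski dense near our point, as in Lemma \ref{fred}, and the claim follows.

\step{IV} Consider a tangent vector to $Z_\infty$ at $(\rho_0,\delta_0)$ which is trivial on $S_\infty$ and on $\W$. It is a deformation of $\rho_0$ on $G_{F,S}$ which is trianguline with constant weights. It is de Rham, because the refinements are non-critical. By purity it lies in $H^1_f(F,\mathrm{ad}^0\rho_0)$, and this group vanishes for every non-CM Hilbert eigenform of regular weight and every $p$ \cite{NT}. As $\alpha\ne\beta$, the parameter is then constant too.

So the tangent space has dimension at most $h+d$. By Step III, $Z_\infty=\E_\infty$ near this point. Thus an open subset of the irreducible space $\mathcal B\times\mathcal C$ maps into $\E_\infty$, and hence all of it does. The point $(b_1,c_1)$ lies over the origin, so $(\rho,\delta)\in\E$.

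\step{V} In the semistable case we also obtain points $(y_i,\delta_i)\in\E_\infty$ tending to $(\rho,\delta)$, which are non-critical with $\alpha\ne\beta$. For these, $\R(\delta_i\tau^{-k_\tau})$ has no non-zero map to either graded piece of the triangulation. So $(y_i,\delta_i\tau^{-k_\tau})\notin Z_\infty$, by Lemma \ref{X}(2). By Step III, applied at $(\rho,\delta\tau^{-k_\tau})$, these points do not lie in $\E_\infty$ for large $i$.

By (E2), $y_i$ then lies in the support of the finitely generated $R_\infty$-module of patched classical forms of this weight. The support is closed, so it contains $\rho$. Thus $\rho$ is modular.
\end{Proof}

\begin{lemma}\label{pot}
Over some totally real Galois extension preserving {\rm(H)}, $\rb$ comes from an eigenform which is potentially ordinary at every place above $p$.
\end{lemma}
\begin{Proof}
This is Taylor's argument \cite{Ta1}. After a quadratic base change and a twist, $\det\rb=\overline\epsilon^{-1}$. Fix a CM elliptic curve over $\Q$ and a large prime $p'$. Consider Hilbert--Blumenthal abelian varieties whose torsion at a prime above $p$ is $\rb^\vee$, and whose torsion at a prime above $p'$ is that of the curve. Their moduli space is smooth and geometrically connected. Tensoring elliptic curves with the ring of multiplications gives real points, and points with good ordinary reduction over finite extensions of $F_v$ for $v|pp'$.

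Moret-Bailly's theorem gives such a variety over a totally real Galois extension disjoint from any given field. It is modular by the Barsotti--Tate lifting theorem at $p'$ (\cite{Ki1}, \cite{BLGG}).
\end{Proof}

\begin{corollary}\label{closure}
Let $\rho\in\X$ be large, with saturated pairs $(\rho|_{G_{F_v}},\delta_v)$ for $v|p$. Then $(\rho,\delta)$ lies in the Zariski closure of the saturated pairs $(\rho',\delta')$ such that $\rho'$ is large, geometric and potentially crystalline, $\delta'$ is potentially the parameter of a refinement, and $\delta'$ has slope zero at the same places as $\delta$.
\end{corollary}
\begin{Proof}
The framed deformation ring of $\rho$ has a presentation over the local framed rings in which the number of generators minus the number of relations is at least $\#S-1-d$ (\cite{Ki3}, 4.1.5). The local spaces have dimension 3 away from $p$, and there are $4\#S-1$ framing variables. By Lemma \ref{X}, $(\rho,\delta)$ therefore lies on an irreducible affinoid $Z$ of dimension at least $d$, all of whose points are large and have local pairs in the $X_{F_v}$.

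By Lemma \ref{pot} and Theorem \ref{patch}, each point of $Z$ maps into one of countably many eigenvarieties. By Baire's theorem, $Z$ maps into a single one. Apply Lemma \ref{fred} to a component $Y\supset Z$ of its preimage. The condition of Lemma \ref{X}(2) holds at all large points of $Y$, so the pairs obtained are saturated over $F$ itself.
\end{Proof}

\begin{corollary}\label{lift}
Let $\rho$ be geometric and satisfy {\rm(H)}. If $\rb$ is modular, then so is $\rho$. In any case, $\rho$ is modular over a totally real Galois extension.
\end{corollary}
\begin{Proof}
We may assume that $\rho$ is large, and semistable above $p$. If it is crystalline, apply Theorem \ref{patch} with refinements of positive slope.

In general, choose any refinements. The proof of Corollary \ref{closure} uses only that the local pairs lie in the $X_{F_v}$. It gives a potentially crystalline geometric lift of $\rb$, potentially ordinary at the places of slope zero. This lift is modular by the first case, so Theorem \ref{patch} applies to $\rho$. The last assertion follows from Lemma \ref{pot}.
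\end{Proof}

\section{A trace formula}
We first record a fact about lifts with prescribed local behaviour.

\begin{lemma}\label{lifts}
Let $p\ge7$, and let $\rb$ be totally odd and irreducible over $F(\zeta_p)$. For each $v\in S$ choose an irreducible component of the generic fibre of the local lifting ring with determinant $\psi$; for $v|p$ use a potentially semistable ring of regular weight. Then the corresponding global ring is finite over $\O$, and has a point in characteristic $0$.
\end{lemma}
\begin{Proof}
Its dimension is at least 1 by \cite{Ki3}, 4.1.5, so it suffices to prove finiteness. This is known for potentially Barsotti--Tate conditions \cite{Sn}, and it depends only on the underlying sets of the special fibres of the local rings. Every potentially semistable special fibre lies in the reduced Emerton--Gee stack, which is covered by finitely many potentially Barsotti--Tate special fibres (\cite{EG}, \S8.6, \cite{CEGS}).
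\end{Proof}

Fix a totally real Galois extension $F'/F$. A large representation which becomes modular over $F'$ belongs to a compatible system over $F$ (\cite{Di1}, \cite{BLGGT}, \S5). It is modular over the fixed field of each decomposition group, so the system is pure and strictly compatible at every place. If the determinant is $\epsilon^{-1}$, we thus obtain a unitary representation $\pi=\otimes\pi_v$ of $\mathrm{PGL}_2(\mathbb A_F^\infty)$, not known to be automorphic, together with weights $2n_\tau+2$.

Fix also a prime $p_0\ge7$, and a place $w\nmid2p_0$ which splits in $F'$ and has $q_w\equiv-1\bmod p_0$. Let $\U$ be the set of such systems which are {\em not} modular over $F$, and which at $w$ are induced from a character of the unramified quadratic extension having order $p_0$ on inertia. This is the device of good dihedral primes from \cite{KW}. The set $\U$ is stable under $\mathrm{Aut}(\mathbb C)$ and under quadratic twists. Restriction to $F'$ has bounded fibres. So the number of members with bounded conductor and weight $n=(n_\tau)$ grows at most polynomially in $n$.

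Let $p\ne p_0$ be prime to $w$. The mod $p$ reduction $\rb$ of a member of $\U$ is irreducible on $G_{F_w}$, hence on $G_{F'}$. By Corollary \ref{lift}, it is not modular, and every geometric lift with determinant $\epsilon^{-1}$ and the same type at $w$ belongs to $\U$. Because of theta series, $\rb$ is not dihedral if $p$ is odd, and is not induced from a CM field if $p=2$. Call such a $p$, and the places above it, {\sl good} if $p\ge7$ and $p$ is unramified in $F$.

Let $K_v=\mathrm{PGL}_2(\O_{F_v})$ have volume 1, and let $I_v$ be its Iwahori subgroup. Put
$$H_v=T_v^2-(q_v+1)1_{K_v},\qquad \phi_v=(q_v+1)(1_{K_v}-1_{I_v}).$$
On every admissible representation of finite length,
\begin{equation}\label{hecke}
\tr H_v=\tr U_v^2+\tr\phi_v,
\end{equation}
as one checks on principal series, special representations and characters.

A {\sl test function} is a $\Q$-valued product $f=\prod f_v$, in which each $f_v$ is $H_v$, $U_v^2$ or a locally constant function on $K_v$, and almost all are $1_{K_v}$. For $x\in\mathrm{PGL}_2$, put $s(x)=(\tr x)^2/\det x$. The character of $\bigotimes_\tau\mathrm{Sym}^{2n_\tau}\otimes\det^{-n_\tau}$ is $P_n(s)$, where the $P_n$ form a basis of the polynomial functions on $F\otimes\mathbb C$. Define a linear form $\Theta_f$ on polynomials by
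$$\Theta_f(P_n)=\sum_{\pi\in\U\ \mathrm{of\ weight}\ n}\tr\pi(f).$$
By stability under $\mathrm{Aut}(\mathbb C)$, it takes rational values on polynomials defined over $\Q$.

\begin{proposition}\label{measure}
For good $p$, the form $\Theta_f$ is integration against a bounded $p$-adic measure on the compact set $s(\mathrm{supp}\prod_{v|p}f_v)\subset F\otimes\Q_p$.
\end{proposition}
\begin{Proof}
\step{I} Identify $\mathbb C$ with $\overline\Q_p$. By (\ref{hecke}), we may assume that $U_v^2$ occurs only above $p$. Let $S$ contain $w$, the places above $p$, and those where $f_v\ne1_{K_v},H_v$. Only finitely many $\rb$ occur, since this is so over $F'$. For $v\in S$ prime to $p$, a pure representation lies on a single component of the local lifting ring, and this component determines $\pi_v|_{K_v}$.

We may therefore fix $\rb$ and these components. Let $R$ be the resulting global ring, with no condition above $p$. The factors of $f$ away from $p$ contribute a constant times an element $T\in R$. Let $R_p$ be the completed tensor product of the unrestricted lifting rings above $p$, and $R^p$ that of the chosen components. By \cite{Ki3}, 4.1.5, on setting the framing variables to zero,
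$$R=(R_p\ot R^p)[[x_1,\dots,x_a]]/(g_1,\dots,g_{a+3\#S+d}).$$

\step{II} Choose a totally real $F''$ of even degree, split above $p$ and disjoint from the splitting field of $\rb\oplus\overline\epsilon$, over which $\rb$ is modular (\cite{Sn}, \S8.2). Choose one place of $F''$ over each $v|p$. Patch definite quaternionic forms over $F''$ with infinite level at the chosen places, and with weight 2 and a fixed deep level elsewhere (\cite{GK}, \cite{CEG}). This gives a module $M$ over $R_p\ot R'$, where $R'$ is a power series ring over the remaining local rings. It has an action of $G=\mathrm{PGL}_2(F\otimes\Q_p)$, and is projective over $\O[[K]]$, where $K=\prod_{v|p}K_v$.

For irreducible locally algebraic $\sigma=\sigma_{sm}\otimes\sigma_{alg}$, the module $M(\sigma)=\sigma\otimes_{\O[[K]]}M$ is maximal Cohen--Macaulay over the corresponding potentially semistable ring. Where $\sigma_{sm}$ is trivial, $T_v$ acts on it as the trace of crystalline Frobenius. By Lemma \ref{lifts} and Corollary \ref{lift}, every tuple of local components carries a modular point. The rank of $M(\sigma)$ on it is therefore the product of the local multiplicities.

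Choose a Noether normalisation $\O[[z]]\subset R'$, where $z$ is a tuple of variables, and regard $M$ as an $R_p[[z]]$-module. Near a pure, hence smooth, point with associated representation $\pi_p$, the module $M(\sigma)$ is then free of rank $m\dim\mathrm{Hom}_K(\sigma_{sm},\pi_p)$ on the potentially semistable locus. Here $m>0$ is independent of $\sigma$ and of the point.

\step{III} Let $\mathcal K$ be the Koszul complex of $(g,z)$ on $M\ot R^p[[x]]$. Its terms are projective over $\O[[K]]$. For each lattice $\sigma^\circ$, the homology of $\mathcal K(\sigma^\circ)$ is finite over $\O$ by Lemma \ref{lifts}. So $\mathcal K$ is homotopy equivalent to a bounded complex of finitely generated projective $\O[[K]]$-modules.

The homology of $\mathcal K(\sigma)$ is supported at members $\pi$ of $\U$. At such a point, the number of equations equals the dimension of the smooth ambient space. The equations cut out a reduced point, by \cite{NT} applied over $F'$. So $\pi$ contributes only in degree 0, with dimension $m\dim\mathrm{Hom}_K(\sigma_{sm},\pi_p)$ and with its own eigenvalues for $T$ and $T_v$. By (\ref{hecke}), $m$ times our part of $\Theta_f(P_n)$ is the Lefschetz trace of $T\prod_{v|p}f_v$ on $\mathcal K$ with coefficients of weight $n$.

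For $K'\subset K$ open, the operator $T[K'yK']$ is induced by a $K'$-linear chain map $\mathcal K\to\O[[K'yK']]\otimes_{\O[[K']]}\mathcal K$. Transfer this map to the finite complex, and take the alternating sum of the diagonal entries of its matrices. The result is a measure on $K'yK'$ whose integral against $P_n(s(\cdot))$ is the Lefschetz trace. Now push forward by $s$.
\end{Proof}

\begin{theorem}\label{trace}
There are $c(s,f)\in\Q$ such that $\Theta_f(P)=\sum_{s\in F}c(s,f)P(s)$. If $c(s,f)\ne0$, then:
\begin{enumerate}
\item all conjugates of $s$ lie in $[0,4]$, and $Ns\in\O_F$, where $N$ is the product of the $q_v^2$ over the places with $f_v=H_v$ or $U_v^2$;
\item $s\in s(\mathrm{supp}\,f_v)$ for every good $v$.
\end{enumerate}
\end{theorem}
\begin{Proof}
By unitarity, $\Theta_f(P_n)$ has polynomial growth. By the integrality of Hecke eigenvalues over the decomposition fields, the numbers $N^{\sum n_\tau}\Theta_f(P_n)$ have bounded denominators. Take coordinates $x_1,\dots,x_d$ dual to a basis of $\O_F$, and let $\|P\|$ be the sum of the absolute values of the coefficients of $P$. There is then an integer $B>1$ such that $|\Theta_f(P)|\le B^{1+\deg P}\|P\|$, and $B^{1+\deg P}\Theta_f(P)\in\Z$ for $P\in\Z[x]$. We may assume that every $p\nmid B$ is good, with $f_v=1_{K_v}$ above $p$.

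Let $i_*\ge i!/B^i$ be the part of $i!$ prime to $B$. The polynomials $x(x-1)\cdots(x-i+1)/i_*$, for $0\le i\le m$, span a lattice of covolume $\prod i_*^{-1}$. For large $m$, Minkowski's theorem gives a non-zero $h$ in this lattice with $\|h\|<B^{-2m}$. For $p\nmid B$ it maps $\Z_p$ to $\Z_p$. Its coefficients are $p$-integral for $p|B$ and for $p>m$.

Let $P=P'\prod h(x_i)^{e_i}$, where $P'$ is a monomial of degree less than $m$ in each variable, and put $e=\sum e_i$. Use Proposition \ref{measure} at the primes $p\le m$ not dividing $B$. We find that $\Theta_f(P)$ has denominator $O(B^{me})$ and absolute value $O((B^m\|h\|)^e)$. So it vanishes for large $e$. Thus $\Theta_f$ kills a power of the ideal $(h(x_1),\dots,h(x_d))$.

For $p\nmid B$, the measure is therefore supported on the finite zero set of this ideal. So $\Theta_f$ is a finite combination of evaluations at algebraic points, and such an expression is unique. The coordinates of these points lie in $\Z_p$ for all $p\nmid B$ and all embeddings. They are therefore rational, and so are the coefficients.

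Part 2 follows from Proposition \ref{measure}. For part 1, multiply $P_n$ by a fixed polynomial which isolates $s$. This shows that $P_n(s)$ satisfies the two bounds stated at the start of the proof, and these force part 1.
\end{Proof}

\section{Modularity of Galois representations}

\begin{theorem}\label{empty}
The set $\U$ has no member of parallel weight $2$.
\end{theorem}
\begin{Proof}
\step{I} Suppose that $\pi_0$ is such a member. Let $K_v^+\subset K_v$ be the image of $\mathrm{SL}_2(\O_{F_v})$. Choose a good place $v_0$ at which $\pi_0$ is unramified. Let $f_{v_0}$ be the characteristic function of $\mathrm{diag}(x,x^{-1})K_{v_0}(1)$ divided by its volume, where $x$ is a unit with $x^4\not\equiv1$. Then $\tr\pi_{0,v_0}(f_{v_0})=2$, and $s\ne0,4$ on the support of $f_{v_0}$.

Consider finite sets $S$ containing $v_0$, the ramified places of $\pi_0$, the places which are not good, and generators of the class group. Let $\Xi_S$ be the group of quadratic characters unramified at the finite places outside $S$. Adding a place to $S$ doubles its order. Call $(S,f)$ {\sl admissible} if:
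\begin{itemize}
\item for $v\in S$, $f_v$ is the characteristic function of a coset of an open normal subgroup of $K_v^+$, divided by its volume, and $f_{v_0}$ is as above;
\item for $v\notin S$, $f_v$ is $1_{K_v}$ or $H_v$.
\end{itemize}
Twisting by $\Xi_S$ preserves $\tr\pi(f)$, which is an algebraic integer in weight 2. It acts freely on $\U$, whose members are large. Hence
$$\theta(S,f)=\frac{\Theta_f(1)}{\#\Xi_S}=\frac1{\#\Xi_S}\sum_sc(s,f)$$
is an integer.

\step{II} Fix $S$ and $(f_v)_{v\in S}$. Let $\mathbb T$ be the finite $\Z_2$-algebra generated by the eigenvalues of the $H_v$, for $v\notin S$, on the finitely many contributing $\pi$ of weight 2. Then $\theta$ defines a linear form on $\mathbb T$. The algebra $\mathbb T$ separates the $\Xi_S$-orbits. So this form is non-zero if the $f_v$, for $v\ne v_0$ in $S$, are supported on sufficiently small subgroups.

Let $L/F$ be a CM quadratic extension. The $H_v$ with $v$ inert in $L$ generate the unit ideal of $\mathbb T$. For otherwise, as $H_v\equiv T_v^2\bmod2$, some mod 2 reduction would have trace zero outside $G_L$. It would then be reducible on $G_L$, which we have excluded.

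By Chebotarev's theorem, each $H_v$ is a limit in $\mathbb T$ of operators $H_{v'}$ at other places with the same splitting behaviour in any finite set of fields $L$. So $\mathbb T$ is spanned over $\Z_2$ by products of $H_v$ at distinct places which include, for every CM quadratic $L$ unramified outside $S$, a place inert in $L$. Call the corresponding $f$ {\sl complete}.

Let $j$ be the least 2-adic valuation of $\theta$ on admissible pairs. We have shown that $j$ is finite, and is attained by a complete $(S,f)$.

\step{III} Let $c(s,f)\ne0$. We show that $c(s,f)/\#\Xi_S\in2^{j+1}\Z_2$, which is a contradiction. By Theorem \ref{trace}, $L=F(\sqrt{s(s-4)})$ is a CM field. By completeness there is $v\notin S$ such that either $v$ ramifies in $L$, or $v$ is inert in $L$ and $f_v=H_v$. Put $q=q_v$. The elements of $\mathrm{PGL}_2(F_v)$ with invariant $s$ form one closed conjugacy class, that of an element $\gamma$ with compact centraliser $L_v^\times/F_v^\times$.

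On the support of $U_v^2$ the invariant is not integral, so $s(s-4)$ is a square there. By (\ref{hecke}) and Theorem \ref{trace}(2), we may therefore replace $H_v$ by $\phi_v$ without changing $c(s,f)$.

The form $\phi\mapsto c(s,f^v\phi)$ on functions on $K_v$ is a finite combination of characters. So it extends to an invariant distribution on the union of the conjugates of $K_v$. By Theorem \ref{trace}(2), this is supported on the class of $\gamma$. It is thus a multiple of the orbital integral $O(\phi)=\int\phi(x^{-1}\gamma x)\,dx$. As it is non-zero, we may take $\gamma\in K_v$, and not scalar modulo $v$. Twisting by a character in $\Xi_{S\cup\{v\}}\setminus\Xi_S$ shows that $\gamma\in K_v^+$, for otherwise $c(s,f)=-c(s,f)$.

Let $f'_v$ be the characteristic function of $\gamma K_v(m)$ divided by its volume, and put $f'=f^vf_v'$. Then $(S\cup\{v\},f')$ is admissible. The finite set in Theorem \ref{trace}(1) is independent of $m$. So for large $m$, part 2 leaves only the term $s$ in $\Theta_{f'}$. Hence
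$$\frac{c(s,f)}{\#\Xi_S}=2\,\frac{O(f_v)}{O(f'_v)}\,\theta(S\cup\{v\},f').$$

It remains to check that the ratio lies in $\Z_2$. The fixed set of $\gamma$ in the tree is a ball of some radius $a$, about a vertex if $v$ is inert and about an edge if $v$ is ramified. The integral $O(1_{K_v})$ counts its vertices, and $O(\phi_v)$ counts the edges leaving it. The integral $O(f'_v)$ is the number of its outermost vertices times the order of the centraliser of $\gamma$ in $K_v/K_v(m)$. In the inert case this gives
$$O(\phi_v)=(q+1)q^a,\qquad O(f'_v)=(q+1)q^{a+m-1}.$$
In the ramified case it gives
$$O(1_{K_v})=2(1+q+\dots+q^a),\qquad O(\phi_v)=2q^{a+1},\qquad O(f'_v)=2q^{a+m}.$$
Since $q$ is odd, the ratio lies in $\Z_2$ in every case.
\end{Proof}

\noindent{\em Proof of Theorem \ref{descent}.} Suppose that $\rho$ is modular over $F'$ but not over $F$. Then it is large. Its compatible system has a member, of residue characteristic $p_0\ge7$, whose reduction $\rb_0$ has image containing $\mathrm{SL}_2(\mathbb F_{p_0})$ over $F'$ \cite{Dim}. After a quadratic base change and a twist, $\det\rb_0=\overline\epsilon^{-1}$. By Corollary \ref{lift}, $\rb_0$ is not modular.

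Choose $w\nmid2p_0$ whose Frobenius is a complex conjugation in the splitting field of $\rb_0$ over $F'(\zeta_{p_0})$. Then $w$ splits in $F'$, we have $q_w\equiv-1\bmod p_0$, and $\rb_0$ has a local lift of the required type at $w$. Lemma \ref{lifts} gives a global lift of weight 2 with this type and with determinant $\epsilon^{-1}$. It is modular over $F'$ by Corollary \ref{lift}, but not over $F$. This contradicts Theorem \ref{empty}.\hfill$\square$

\medskip\noindent{\em Proof of Theorem \ref{main}.} The first part follows from Corollary \ref{lift} and Theorem \ref{descent}. If $\rho$ is large and trianguline, the representations $\rho'$ of Corollary \ref{closure} are modular by the first part, so $\rho$ is overconvergent. The converse follows from the closedness assertion of Lemma \ref{X}(2).\hfill$\square$

\section{Applications}
The first application in \cite{JM} concerns residual representations over $\Q$, and the second concerns semistable elliptic curves over $\Q(\sqrt2)$ and $\Q(\sqrt{17})$. The latter has been extended to all curves over real quadratic fields, totally real cubic fields, and totally real quartic fields not containing $\sqrt5$ (\cite{FLS}, \cite{DNS}, \cite{Box}).

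\begin{corollary}
Every abelian variety of $\GL$-type over a totally real field is modular. In particular, so is every elliptic curve.
\end{corollary}
\begin{Proof}
The two-dimensional $\lambda$-adic representations are geometric. By Faltings's theorems, almost all of them have absolutely irreducible reduction. Apply Theorem \ref{main}.
\end{Proof}

We can also treat some representations for which (H) fails.

\begin{corollary}
Let $\rho$ be geometric, and potentially crystalline and ordinary of parallel weight $2$ above $p$. Then $\rho$ is modular, whatever its reduction.
\end{corollary}
\begin{Proof}
By the main theorem of \cite{Th}, $\rho$ is potentially modular and lies in a compatible system over $F$. We may assume that $\rho$ is large. Almost all members of the system then have irreducible reduction \cite{Dim}, and Theorem \ref{main} applies to them.
\end{Proof}

\begin{thebibliography}{99}\small
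\bibitem{BLGG} T. Barnet-Lamb, T. Gee, D. Geraghty, Congruences between Hilbert modular forms: constructing ordinary lifts, Duke Math. J. 161 (2012).
\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, Potential automorphy and change of weight, Ann. of Math. 179 (2014).
\bibitem{Bel} R. Bellovin, Modularity of trianguline Galois representations, arXiv:2108.02823.
\bibitem{Be} L. Berger, Construction de $(\varphi,\Gamma)$-modules: repr\'esentations $p$-adiques et $B$-paires, Algebra Number Theory 2 (2008).
\bibitem{Box} J. Box, Elliptic curves over totally real quartic fields not containing $\sqrt5$ are modular, arXiv:2103.13975.
\bibitem{BHS} C. Breuil, E. Hellmann, B. Schraen, Une interpr\'etation modulaire de la vari\'et\'e trianguline, Math. Ann. 367 (2017).
\bibitem{Bu} K. Buzzard, Eigenvarieties, in {\sl $L$-functions and Galois representations} (2007).
\bibitem{CEG} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v sk\=unas, S. W. Shin, Patching and the $p$-adic local Langlands correspondence, Camb. J. Math. 4 (2016).
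\bibitem{CEGS} A. Caraiani, M. Emerton, T. Gee, D. Savitt, The geometric Breuil--M\'ezard conjecture for two-dimensional potentially Barsotti--Tate Galois representations, Algebra Number Theory 19 (2025).
\bibitem{Co} P. Colmez, Les nombres alg\'ebriques sont denses dans $B_{dR}^+$, Ast\'erisque 223 (1994).
\bibitem{Di1} L. Dieulefait, Existence of families of Galois representations and new cases of the Fontaine--Mazur conjecture, J. reine angew. Math. 577 (2004).
\bibitem{Di2} L. Dieulefait, A modularity lifting theorem for crystalline representations of multiplicity-free weight, arXiv:2612.01949; see also arXiv:2611.32569.
\bibitem{DP} L. Dieulefait, A. Pacetti, Serre's conjectures for $\Q(\sqrt{13})$, arXiv:2610.38884.
\bibitem{DNS} M. Derickx, F. Najman, S. Siksek, Elliptic curves over totally real cubic fields are modular, Algebra Number Theory 14 (2020).
\bibitem{Dim} M. Dimitrov, Galois representations modulo $p$ and cohomology of Hilbert modular varieties, Ann. Sci. ENS 38 (2005).
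\bibitem{DT} A. Dotto, J. Thorne, On the modularity of residually reducible Galois representations of rank 2, arXiv:2610.41764.
\bibitem{Em} M. Emerton, Local-global compatibility in the $p$-adic Langlands programme for $\mathrm{GL}_{2/\Q}$, preprint (2011).
\bibitem{EG} M. Emerton, T. Gee, {\sl Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts} (2023).
\bibitem{FKP} N. Fakhruddin, C. Khare, S. Patrikis, Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations, Duke Math. J. 170 (2021).
\bibitem{FF} L. Fargues, J.-M. Fontaine, Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique, Ast\'erisque 406 (2018).
\bibitem{FLS} N. Freitas, B. Le Hung, S. Siksek, Elliptic curves over real quadratic fields are modular, Invent. Math. 201 (2015).
\bibitem{GK} T. Gee, M. Kisin, The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations, Forum Math. Pi 2 (2014).
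\bibitem{JM} F. Jarvis, J. Manoharmayum, On the modularity of supersingular elliptic curves over certain totally real number fields, arXiv:0708.3942.
\bibitem{Ji} Y. Jiang, Classicality for Hilbert modular forms, arXiv:2605.18426.
\bibitem{KL} K. Kedlaya, R. Liu, On families of $(\varphi,\Gamma)$-modules, Algebra Number Theory 4 (2010).
\bibitem{KPX} K. Kedlaya, J. Pottharst, L. Xiao, Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules, J. Amer. Math. Soc. 27 (2014).
\bibitem{KT} C. Khare, J. Thorne, Automorphy of some residually $S_5$ Galois representations, arXiv:1503.03796.
\bibitem{KW} C. Khare, J.-P. Wintenberger, Serre's modularity conjecture I, II, Invent. Math. 178 (2009).
\bibitem{Ki1} M. Kisin, Moduli of finite flat group schemes, and modularity, Ann. of Math. 170 (2009).
\bibitem{Ki2} M. Kisin, Potentially semi-stable deformation rings, J. Amer. Math. Soc. 21 (2008).
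\bibitem{Ki3} M. Kisin, Modularity of 2-dimensional Galois representations, in {\sl Current developments in mathematics 2005}.
\bibitem{NSW} J. Neukirch, A. Schmidt, K. Wingberg, {\sl Cohomology of number fields}, 2nd edition.
\bibitem{NT} J. Newton, J. Thorne, Adjoint Selmer groups of automorphic Galois representations of unitary type, J. Eur. Math. Soc. 25 (2023).
\bibitem{SW} C. Skinner, A. Wiles, Base change and a problem of Serre, Duke Math. J. 107 (2001).
\bibitem{Sn} A. Snowden, On two dimensional weight two odd representations of totally real fields, arXiv:0905.4266.
\bibitem{Tate} J. Tate, $p$-divisible groups, in {\sl Proceedings of a conference on local fields} (1967).
\bibitem{Ta1} R. Taylor, Remarks on a conjecture of Fontaine and Mazur, J. Inst. Math. Jussieu 1 (2002).
\bibitem{Ta2} R. Taylor, On icosahedral Artin representations II, Amer. J. Math. 125 (2003).
\bibitem{Th} J. Thorne, Towards the Fontaine--Mazur conjecture for $\GL$, arXiv:2608.07186.
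\bibitem{WE} C. Wang-Erickson, Algebraic families of Galois representations and moduli spaces, Math. Ann. 371 (2018).
\end{thebibliography}
\end{document}
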